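\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\let\d=\partial
\let\eps=\varepsilon
\let\wt=\widetilde
\def\cD{{\mathcal D}}
\def\cI{{\mathcal I}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cR{{\mathcal R}}
\def\cT{{\mathcal T}}
\def\R{{\mathbb R}}
\def\div{\mathop{\rm div}\nolimits}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]

\begin{document}
\title[Implosion from small Sobolev data]
{Implosion from small Sobolev data for the three-dimensional compressible Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Small localized irrotational perturbations of a gas at rest break down by forming shocks, while the density and the velocity remain close to equilibrium. Smooth imploding solutions, in which these quantities become infinite, have so far been obtained from large data.

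We prove that implosion also occurs for data that are \emph{arbitrarily small in $H^s(\R^3)$, however large $s$ is}. This holds for every adiabatic exponent $\gamma>1$. The data are smooth, radial and compactly supported perturbations of a constant state of positive density. No shock forms before the collapse, which is exactly self-similar. For data of size $\eps$, it takes place before time $\exp(\eps^{-1-\kappa})$, where $\kappa>0$ is arbitrary.
\end{abstract}
\maketitle

This paper deals with the first singularity of a slightly perturbed gas at rest. The gas fills $\R^3$ and obeys the isentropic Euler equations
$$
\left\{\begin{array}{l}
\d_t\rho+\div(\rho u)=0,\\[0.5ex]
\d_t(\rho u)+\div(\rho u\otimes u)+\nabla P(\rho)=0,
\end{array}\right.\leqno(E)
$$
with density $\rho>0$, velocity $u$ and pressure $P(\rho)=\rho^\gamma/\gamma$, $\gamma>1$. Put $\ell:=2/(\gamma-1)$ and let $c:=\rho^{1/\ell}$ be the sound speed. The pair $U:=(u,c)$ satisfies
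\begin{equation}\label{eq:uc}
\d_tu+u\cdot\nabla u+\ell c\nabla c=0,\qquad \ell(\d_tc+u\cdot\nabla c)+c\div u=0.
\end{equation}
This system is reversible in time, and invariant under the transformations
\begin{equation}\label{eq:scaling}
U(t,x)\longmapsto \frac{t_0}{x_0}\,U(t_0t,x_0x),\qquad t_0,x_0>0.
\end{equation}
The state of rest is $\bar U:=(0,1)$.

Perturbations of $\bar U$ in $H^s$, $s>5/2$, give rise to local classical solutions \cite{Kato,Majda}. These may cease to exist in finite time even if the data are small \cite{Sideris}. For small irrotational perturbations supported in a fixed ball, the breakdown has been described by S. Alinhac \cite{Alinhac}, H. Yin \cite{Yin}, D. Christodoulou \cite{Chr}, and D. Christodoulou and S. Miao \cite{CM}. It is a shock: the gradient blows up, but $U$ stays close to $\bar U$. Shocks with vorticity are studied in \cite{BSV,LS}. For small radial data with tails, open sets leading to gradient blow-up or to global existence were recently found in \cite{ASY}.

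In an \emph{implosion}, $\rho$ and $u$ themselves become infinite. The subject goes back to the converging shocks of G. Guderley \cite{Gud}, see also \cite{Laz}. Continuous self-similar implosions were constructed by H. K. Jenssen and C. Tsikkou \cite{JT} and by H. K. Jenssen \cite{Jenssen}. Smooth ones were discovered by F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel \cite{MRRS1} for almost every $\gamma$, and obtained for every $\gamma$ by T. Buckmaster, G. Cao-Labora and J. G\'omez-Serrano \cite{BCG}. We shall use their result in the following form\footnote{The properties of the profiles are collected in \cite[Section 1.3]{CGSS}.}, where
$$
\lambda_\gamma:=1+\frac2{(1+\sqrt\ell)^2}\ \hbox{ if }\ \ell\geq3,\qquad
\lambda_\gamma:=\frac{\ell+3}{\ell+\sqrt3}\ \hbox{ if }\ \ell\leq3.
$$

\begin{thm}[\cite{BCG,MRRS1}]\label{th:profile}
For every $\gamma>1$ there exist $\lambda_*\in(1,\lambda_\gamma)$ and a smooth radial pair $({\sf u},{\sf c})$ on $\R^3$, with ${\sf c}>0$, such that
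$$
U^{\rm imp}(t,x):=\lambda_*^{-1}(-t)^{1/\lambda_*-1}({\sf u},{\sf c})\bigl((-t)^{-1/\lambda_*}x\bigr)
$$
solves \eqref{eq:uc} for $t<0$. Moreover $|\nabla^j({\sf u},{\sf c})(y)|\leq C_j\langle y\rangle^{1-\lambda_*-j}$ for all $j\geq0$ and, identifying ${\sf u}$ with its radial component,
\begin{equation}\label{eq:repuls}
1+\d_r{\sf u}-|\d_r{\sf c}|>0.
\end{equation}
\end{thm}

These profiles have led to imploding solutions with finite energy, with constant density at infinity, without symmetry, and with viscosity \cite{MRRS2,BCG,CGSS,SWWZ}. Their instability is studied in \cite{CRS}, and stable non-isentropic implosions are constructed in \cite{CSV}. In all these works the solution is close to the imploding profile from the start. The relative oscillation of the density and the Mach number are then of order one, and neither is affected by \eqref{eq:scaling}. By concentrating such data one can make them small in $H^s$ only if $s<3/2$.

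This leaves a basic question, which to our knowledge was open. \emph{If the data are close enough to $\bar U$ in a Sobolev space of high order, does the solution stay bounded up to its first singularity?} Linear acoustics suggests that it does, since $H^s$ norms are conserved and control the amplitude. The results on shock formation point in the same direction. We show that the answer is negative.

The reason may be seen on a converging spherical wave $F(r+t)/r$. In linear theory, its amplitude at the center is of the order of the \emph{slope} $F'$. In the nonlinear problem, $F$ evolves by a Burgers equation in the variable $\log r$ \cite{John,Hor}. A wave of size $\eps$ that comes from a distance $e^{C/\eps}$ therefore has time to steepen. If it is about to break when it reaches the center, the amplitude there is no longer small. What has to be proved is that such a wave can be led to an implosion without any shock on the way. This requires control of a flow that is close neither to rest nor to $U^{\rm imp}$.

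The result is stated in Section \ref{s:main}, and Section \ref{s:line} sets up the radial equations. The large amplitude stage is treated in Sections \ref{s:family} and \ref{s:modul}, and the small amplitude stage in Section \ref{s:small}. The two are joined in Section \ref{s:end}.

\section{Main result}\label{s:main}

\begin{thm}\label{th:main}
Let $\gamma>1$ and let $U^{\rm imp}$ be any solution as in Theorem \ref{th:profile}. Let $s\geq3$ and $\kappa>0$. For every small enough $\eps>0$, there exist radial data with $(\rho_0-1,u_0)\in C_c^\infty(\R^3)$ and
$$
\|(\rho_0-1,u_0)\|_{H^s(\R^3)}\leq\eps,
$$
and a time $T_\eps\leq\exp(\eps^{-1-\kappa})$, with the following properties.
\begin{itemize}
\item The corresponding solution of $(E)$ is $C^\infty$, with positive density, on
$$\bigl([0,T_\eps]\times\R^3\bigr)\setminus\{(T_\eps,0)\}.$$
\item For some $\theta>0$, one has $U(t,x)=\theta\, U^{\rm imp}(t-T_\eps,x/\theta)$ near $(T_\eps,0)$.
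\end{itemize}
In particular $\|u(t)\|_{L^\infty}\to\infty$ as $t\to T_\eps$ and, for $t$ close to $T_\eps$,
$$
\rho(t,0)=C_\eps(T_\eps-t)^{-\ell(1-1/\lambda_*)}\quad\hbox{with }\ C_\eps>0.
$$
\end{thm}

We add a few comments.
\begin{enumerate}
\item A diagonal argument gives one sequence of imploding data that tends to $\bar U$ in every $H^s$. The flows are irrotational. They also solve the full Euler system, with constant entropy.
\item In one dimension, data of small oscillation give solutions of small oscillation \cite{GL}. By Theorem \ref{th:main}, in three dimensions no Sobolev norm of the data controls the amplitude, even while the solution is smooth.
\item There is no conflict with \cite{Chr,CM,Yin}, because the support of our data grows as $\eps\to0$. The bound on $T_\eps$ is close to the time $e^{C/\eps}$ at which localized data form shocks.
\item The phenomenon is inviscid. With a fixed positive viscosity, small $H^3$ data give global solutions \cite{MN}.
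\item The data are specially prepared. We make no claim about stability or genericity.
\end{enumerate}

We reverse time throughout the proof, so that the implosion becomes an expansion issued from $(0,0)$. The task is to choose the far field so that this expansion stays smooth and eventually becomes small in $H^s$, up to a dilation. There are three steps.

First, we embed the reversed profile in a connected two-parameter family of self-similar expansions that accumulates at $\bar U$. In general, these have limited regularity on their sonic cone. Second, we let the two parameters vary slowly with $\log r$ in the data. The resulting solution is smooth, and drifts along the family until it is close to $\bar U$ in $C^1$. Its higher derivatives are then finite, but uncontrolled. Third, we add a small tail of order $r^{-\beta}$, with $\beta$ close to $1$, cut off at a large radius $R$. The tail makes the outgoing wave rarefactive. By time $\exp(R^\beta)$, all its fine structure has been stretched to a length at least of order $R^\beta$, and a dilation by the factor $R$ gives the theorem.

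\section{The radial system as a transport equation on the line}\label{s:line}

From now on all solutions are radial, and $u$ denotes the radial velocity. We extend $u$ as an odd function and $c$ as an even function of $r\in\R$, and write $\wt f(t,r):=f(t,-r)$. A \emph{smooth solution} is smooth as a function of $(t,x)$ and has $c>0$. Set
$$
\d_\pm:=\d_t+(u\pm c)\d_r,\quad w:=u+\ell c,\quad W:=\d_rw,\quad Z:=\wt W=\d_r(u-\ell c),\quad q:=\frac ur,
$$
and $a:=(\ell+1)/(2\ell)$, $b:=(\ell-1)/(2\ell)$. Then $\d_r(u+c)=aW+bZ$ and $\d_\pm\wt f=\wt{\d_\mp f}$. By a \emph{characteristic} we always mean an integral curve of $\d_+$. It represents an incoming wave while $r<0$, and an outgoing wave once $r>0$. Note that $\|W\|_{L^\infty(\R)}$ controls $\|\nabla U\|_{L^\infty(\R^3)}$.

System \eqref{eq:uc} gives
\begin{equation}\label{eq:first}
\d_+u=cZ,\quad \d_-u=-cW,\quad \ell\d_+c=-c(Z+2q),\quad \ell\d_-c=-c(W+2q).
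\end{equation}
Hence $\d_+w=-2cq$. Differentiating in $r$, as in \cite{Lax}, we get the Riccati equation
\begin{equation}\label{eq:W}
\d_+W=-(aW+bZ)W-\frac q\ell(W-Z)-\frac cr(W+Z-2q).
\end{equation}
The singular term disappears if one considers
$$
Y:=rW+2u+\ell(c-1).
$$
Indeed, \eqref{eq:first} and \eqref{eq:W} yield
\begin{equation}\label{eq:Y}
\d_+Y=rQ,\qquad Q=Q(W,Z,q):=-(aW+bZ)W+qW-\frac q\ell(W-Z).
\end{equation}
It will matter that $Q$ has no term in $Z^2$. The odd and even parts of $Y$ are $r^{-1}\d_r(r^2u)$ and $\ell\d_r(r(c-1))$. Therefore
\begin{equation}\label{eq:inv}
u(r)=\frac12\int_{-1}^1\vartheta\, Y(\vartheta r)\,d\vartheta,\qquad \ell(c(r)-1)=\frac12\int_{-1}^1Y(\vartheta r)\,d\vartheta.
\end{equation}

To handle higher derivatives, let $Y_k:=\d_-^kY$. We call $u$, $c-1$, $Y_i$ and $\wt Y_i$ $(i\geq0)$ the \emph{fields}. We give weight $0$ to $u$ and $c-1$, weight $i$ to $Y_i$ and $\wt Y_i$, and weight $1$ to $r^{-1}$. The following lemma is proved in the appendix.

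\begin{lem}\label{l:jets}
Let $U$ be a smooth solution, $k\geq1$ and $g:=|W|+|Z|+|q|$.
\begin{enumerate}
\item[(i)] On the whole line, $\d_+Y_1={\sf a}Y_1+{\sf b}$, where ${\sf a}$ and ${\sf b}$ are polynomials in $(W,Z,q,c,r)$ with $|{\sf a}|\leq Cg$ and $|{\sf b}|\leq Cg^2(c+|r|g)$.
\item[(ii)] For $r\neq0$, $\d_+Y_k$ is a polynomial $\cP_k$ in $r^{-1},u,c-1,\wt Y,Y_0,\dots,Y_k$. Each monomial has weight $k+1$. It contains $r^{-1}$ and at least two fields, one of which is not $\wt Y$. The part of $\cP_k$ of degree one in $r^{-1}$ is
$$
\frac1r\Bigl(\bigl({\sf l}_k-(k+2)aY\bigr)Y_k+\sum_{i=1}^{k-1}{\sf n}_{k,i}Y_iY_{k-i}\Bigr),
$$
where ${\sf l}_k$ is a linear form in $(u,c-1,\wt Y)$ and the ${\sf n}_{k,i}$ are constants.
\item[(iii)] For $r\neq0$, each of $\d_r^ku$, $\d_r^kc$ and $\d_r^kY-(-2c)^{-k}Y_k$ is a sum of monomials of weight $k$, multiplied by powers of $c^{-1}$. Each monomial contains $r^{-1}$ and at least one field.
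\item[(iv)] Let $r_0>0$ and $m_i:=\sup_{|r|\leq r_0}|\d_r^iY|$. For $|r|\leq r_0$,
$$|\d_+\d_r^kY|\leq C_k\sum_{i=1}^km_im_{k+1-i}.$$
\end{enumerate}
\end{lem}

No derivative of $\wt Y$ occurs in (ii). This is why an incoming wave can cross a rough outgoing wave without losing regularity.

\section{A connected family of self-similar expansions}\label{s:family}

For $\pi=(\lambda,M)\in(1,\lambda_\gamma)\times\R$, put $\delta:=\lambda-1$. We look for a solution on $t>0$ of the form
\begin{equation}\label{eq:ss}
U_\pi(t,r)=t^{1/\lambda-1}U_\pi(1,\xi),\quad \xi:=rt^{-1/\lambda},\qquad U_\pi(0,r)=(M,1)\,r^{-\delta}\ \hbox{ for }r>0.
\end{equation}
Evaluating all functions at $(1,\xi)$, we define
$$
\Phi(\xi):=\frac\xi\lambda-u-c,\qquad
\cR_\xi(G):=G-(aG+bZ)G-\frac q\ell(G-Z)-\frac c\xi(G+Z-2q).
$$
The equations for $w$ and $W$ then become
\begin{equation}\label{eq:Phi}
\Phi W=2cq-\frac\delta\lambda w,\qquad -\Phi\,\d_rW=\cR_\xi(W).
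\end{equation}

\begin{prop}\label{p:family}
There is a connected open set $\cO\subset(1,\lambda_\gamma)\times\R$ and, for each $\pi\in\cO$, a solution \eqref{eq:ss} with $c>0$ and a number $\xi_s>0$, such that the following hold.
\begin{enumerate}
\item[(i)] $U_\pi$ is $C^1$ for $t>0$, and smooth off the cone $|r|=\xi_st^{1/\lambda}$, up to $t=0$. The map $\pi\mapsto W_\pi(1,\cdot)$ is continuous from $\cO$ to $C_0(\R)$.
\item[(ii)] Inside the cone, $\d_ru_\pi\geq0$ and $u_\pi/r\geq0$. Moreover $(\ell+2)\delta<3$.
\item[(iii)] The \emph{sonic curve} $r=\xi_st^{1/\lambda}$ is a characteristic. Every other characteristic starts from a point $(0,\alpha)$ with $\alpha\neq0$, and meets each of the curves $r=0$ and $r=-\xi_st^{1/\lambda}$ at most once.
\item[(iv)] One has $\cR_{\xi_s}(G)=-a(G-G_1)(G-G_2)$ with $G_1=W_\pi(1,\xi_s)$. The gap $G_1-G_2$ is positive and continuous on $\cO$.
\item[(v)] For some $\pi_*\in\cO$, $U_{\pi_*}$ is the time reversal of $U^{\rm imp}$, up to \eqref{eq:scaling}.
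\item[(vi)] There are $\pi_n\in\cO$ with $\pi_n\to(1,0)$ and $\|W_{\pi_n}(1,\cdot)\|_{L^\infty}\to0$.
\end{enumerate}
\end{prop}

The phase plane used below is classical \cite{Gud,Laz}. The inner orbit of Step 2 appears in \cite[Lemma 3.1]{MRRS1}, and continuous solutions with $\lambda$ close to $1$ appear in \cite{Jenssen}. We give a full proof because we need the whole family, and in particular its connectedness.

\begin{proof}
For $r>0$, write $(u,c)=\frac r{\lambda t}(V,S)$, and let a prime denote the derivative in $\zeta:=\log\xi$. With
$$
\Delta:=(1-V)^2-S^2,\qquad H(V):=\delta\bigl(V+\ell(1-V)\bigr)-2V(1-V),
$$
System \eqref{eq:uc} reduces, off $\Delta=0$, to $\Delta\,(V',S')=-f$, where
$$
f_1:=(3V-\ell\delta)\Delta+(1-V)H,\qquad f_2:=S\bigl(\Delta+H/\ell\bigr).
$$
Let $V_e:=\ell\delta/3$ and $V_m:=\ell\lambda/(\ell+3)$. We have the identity
\begin{equation}\label{eq:id}
\ell(1-V)f_2-Sf_1=(\ell+3)S\Delta\,(V_m-V).
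\end{equation}
Since $\d_Sf_1=-6S(V-V_e)$, it follows that for $V_e<V<1$ and $S>0$,
\begin{equation}\label{eq:sign}
f_1=0\quad\Longrightarrow\quad f\cdot\nabla f_1\ \hbox{ has the sign of }\ \Delta\,(V-V_m).
\end{equation}

\subsubsection*{Step 1: the sonic point}
The condition $1<\lambda<\lambda_\gamma$ means that
$$
\delta=\frac{2y}{(\ell+y)(1+y)}\quad\hbox{for some }\ y>\max(\sqrt\ell,\sqrt3).
$$
This gives $(\ell+2)\delta<3$. The roots of $H$ are $V_s:=\ell/(\ell+y)$ and $y/(1+y)>V_s$. Furthermore
$$
V_e<\frac23V_s,\qquad (\ell+3)(V_m-V_s)=\frac{\ell(y^2-3)}{(\ell+y)(1+y)}>0.
$$
Let $S_s:=1-V_s$, $h_1:=-\frac{dH}{dV}(V_s)>0$ and $h_2:=3(V_s-V_e)>0$. The point $P_s:=(V_s,S_s)$ is a zero of $f$, and
$$
Df(P_s)=-S_s\begin{pmatrix}2h_2+h_1&2h_2\\ 2S_s+h_1/\ell&2S_s\end{pmatrix}.
$$
The displayed matrix has positive entries. Its determinant is positive as well, because $\ell S_s-h_2=(\ell+3)(V_m-V_s)$. It therefore has eigenvalues $0<\mu_1<\mu_2$, and $P_s$ is an attracting node of $f$. The components of the fast eigenvector (for $\mu_2$) have the same sign, and those of the slow one have opposite signs. The vector $(1,-1)$ is not an eigenvector.

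Every orbit that tends to $P_s$ is tangent to an eigenvector $e$. It reaches $P_s$ at a finite value of $\zeta$, and
\begin{equation}\label{eq:slope}
(V',S')\longrightarrow-\frac{\mu_i\,e}{2(e_1+e_2)}\cdotp
\end{equation}
In polar coordinates centered at $P_s$, the two slow half-lines become hyperbolic sinks, near which $f/\Delta$ is smooth. Hence convergence to $P_s$ along a slow half-line is an open condition on the orbit and on $\lambda$. The corresponding solutions depend continuously on these parameters in $C^1$, up to $P_s$.

\subsubsection*{Step 2: the inner orbit}
In terms of $z:=S^{-2}$, the system is smooth near $z=0$:
$$
V'=-3(V-V_e)+z(1-V)H+O(z^2),\qquad z'=2z+O(z^2).
$$
So $(V_e,0)$ is a saddle. On the branch $z>0$ of its unstable manifold, $V$ and $z/\xi^2$ are smooth functions of $\xi^2$, and the latter is positive. This gives a solution that is smooth at the center. As $V=V_e+\frac15(1-V_e)H(V_e)z+O(z^2)$, the orbit starts in
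$$
\cI:=\{V_e<V<V_s,\ \ S>1-V,\ \ f_1>0\}.
$$
There $\Delta<0$, so the orbit follows $f$ as $\zeta$ increases, and $V$ increases.

The orbit cannot leave $\cI$. On $S=1-V$ with $V<V_s$, both components of $f$ are positive. On $f_1=0$ we use \eqref{eq:sign}. On $V=V_s$ with $S>S_s$, we have $f_1<0$. Moreover, the condition $f_1>0$ bounds $S$ when $V$ is away from $V_e$. The limit set thus lies in $\{f_1=0\}$ and on a line $V=\hbox{const}$. It is a single zero of $f$, which can only be $P_s$. Since $V<V_s$ and $S>S_s$ in $\cI$, the approach is along the slow direction. Finally, $V>0$ and $V'>0$, which will give (ii).

\subsubsection*{Step 3: the outer orbits}
Near the origin $O$, we have $(V',S')=-\lambda(V,S)+O(V^2+S^2)$. For each $M$, there is a unique solution such that $e^{\lambda\zeta}(V,S)\to\lambda(M,1)$ as $\zeta\to\infty$. It is smooth in $e^{-\lambda\zeta}=t/r^\lambda$ and continuous in $(\lambda,M)$, including at $\lambda=1$. Every orbit in $S>0$ that tends to $O$ is one of these.

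Let $\Omega:=\{S>0,\ V+S<1\}$. In $\Omega$, orbits follow $f$ as $\zeta$ decreases. We define $\cO$ as the set of those $(\lambda,M)$ whose orbit stays in $\Omega$ and reaches $P_s$ along the slow direction. It does so at some $\zeta=\log\xi_s$. By Step 1, $\cO$ is open. We translate the inner solution in $\zeta$ so that it reaches $P_s$ at the same value. By \eqref{eq:slope} the junction is $C^1$. This proves (i) and (ii).

Along a characteristic, $t\,d\xi/dt=-\Phi(\xi)$. The function $\Phi$ is positive for $\xi>\xi_s$ and negative for $0\leq\xi<\xi_s$. For $\xi<0$ we have
\begin{equation}\label{eq:neg}
-\Phi=c+|\xi|(1-V)/\lambda>0.
\end{equation}
Since $\Phi=\xi/\lambda+O(|\xi|^{-\delta})$ at infinity, (iii) follows.

For (iv), consider a one-sided solution that reaches $P_s$ at $\xi_s$ along either eigenvector. The first relation of \eqref{eq:Phi}, written at $-\xi_s$, shows that $Z(\xi_s)$ is the same in both cases. Its derivative at $\xi_s$, where $\Phi$ vanishes, gives $\cR_{\xi_s}(W)=0$. By \eqref{eq:slope}, $aW+bZ=(1-\mu_i/2)/\lambda$. We have thus found both roots of $\cR_{\xi_s}$, and $G_1-G_2=(\mu_2-\mu_1)/(2a\lambda)$.

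The reversal of $U^{\rm imp}$ is smooth at the center, so it follows the inner orbit up to $P_s$. By \eqref{eq:repuls}, $\xi(1-V-S)$ is increasing, so it lies in $\Omega$ afterwards. It leaves $P_s$ along the slow direction because it is $C^1$, and it tends to $O$ because it decays. This proves (v).

\subsubsection*{Step 4: connectedness}
As $\cO$ is open, it is enough to show that each section $\cO_\lambda:=\{M:(\lambda,M)\in\cO\}$ is a nonempty interval.

For small $\theta>0$, consider the point $P_\theta:=(V_s,S_s-\theta)$ and the triangle
$$
\cT:=\{V>V_s,\ \ V+S<1,\ \ V-\ell S<V_s-\ell(S_s-\theta)\}.
$$
We have $f_1>0$ on its first side and $f_1+f_2<0$ on the second. In addition,
$$
f_1-\ell f_2=\Delta\Bigl(3V-\ell\delta-\ell S+\frac H{1-V+S}\Bigr),
$$
and the bracket is close to $h_2-\ell S_s<0$ on $\cT$. So the orbit of $f$ from $P_\theta$ stays in $\cT$, and $V-\ell S$ decreases along it. Its limit set lies on the second side, and is therefore $P_s$. The approach is slow, since $V>V_s$ and $S<S_s$ in $\cT$.

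For increasing $\zeta$, the same orbit stays in $\{V<V_s,\ 0<S<S_s\}$. There
$$
S'\leq-S,\qquad V'=-V\,\frac{\lambda-V}{1-V}+O(S^2),
$$
so it tends to $O$. Hence $\cO_\lambda\neq\emptyset$.

Now take two elements of $\cO_\lambda$. Together with $O$ and $P_s$, their orbits bound a Jordan domain $\cD\subset\Omega$. By \eqref{eq:sign}, $V$ has no local maximum larger than $V_m$ along these orbits. So $\cD\subset\{V<V_m\}$ and, by \eqref{eq:id}, $f$ does not vanish in $\cD$. In particular $\cD$ contains no periodic orbit. An orbit with an intermediate value of $M$ lies in $\cD$. As $O$ is a source of $f$, the Poincar\'e--Bendixson theorem shows that it tends to $P_s$. It lies between two curves tangent to the same slow half-line, so it is tangent to it too. Thus $\cO_\lambda$ is an interval.

\subsubsection*{Step 5: the limit $\lambda\to1$}
As $\lambda\to1$, we have $P_s\to(0,1)$ and $h_2-\ell S_s\to-\ell$. So $\theta$ may be kept fixed in Step 4. The point $P_\theta$ tends to $(0,1-\theta)$, which lies on the orbit $V\equiv0$ of the system with $\lambda=1$. By continuous dependence, $M\to0$ and $\limsup\|V\|_{L^\infty}\leq C\theta$. Letting $\theta$ tend to $0$ slowly, we get $\pi_n\to(1,0)$ with $\|V\|_{L^\infty}\to0$.

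We work at $t=1$, where $q=V/\lambda$. By \eqref{eq:Phi} and \eqref{eq:neg}, $W\to0$ uniformly on $\xi\leq0$. In other words, $Z\to0$ uniformly on $\xi\geq0$. As $u\to0$ locally uniformly and $c(1,\xi)\to1$ for large $\xi$, we infer that $c\to1$ and $\Phi\to\xi-1$ locally uniformly. Also, $\Phi\geq\xi/2$ and $|U_{\pi_n}|\leq C$ for large $\xi$. The first relation of \eqref{eq:Phi} now gives $W\to0$ uniformly outside any neighborhood of $\xi=1$.

If $\|W\|_{L^\infty}$ did not tend to $0$, it would be attained, along a subsequence, at points $\xi_n\to1$. There $\cR_{\xi_n}(W)=0$, by \eqref{eq:Phi} if $\xi_n\neq\xi_s$ and by (iv) otherwise. Since $c/\xi\to1$ and $Z,q\to0$, this reads $aW^2=o(1)(1+|W|)$, a contradiction. This proves (vi).
\end{proof}

\section{Global existence for slowly modulated data}\label{s:modul}

Let $\Pi:=([0,1]\times\R)\setminus\{(0,0)\}$. The goal of this section is the following statement.

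\begin{prop}\label{p:core}
There are smooth solutions $U_n$ on $\Pi$, each equal near $(0,0)$ to an image of $U_{\pi_*}$ under \eqref{eq:scaling}, such that at time $t=1$:
\begin{itemize}
\item $U_n\to\bar U$ in $C^1_{loc}(\R)$ and in $C^\infty_{loc}(\{|r|>2\})$,
\item $\d_rY[U_n]\to0$ locally uniformly on $(-\infty,1)$.
\end{itemize}
\end{prop}

We first show that, away from the sonic curve, uniform convergence implies convergence of the derivatives.

\begin{lem}\label{l:upgrade}
Let $U$ be one of the $U_\pi$, or else $\bar U$, whose sonic curve is taken to be $r=t$. Let $U_n$ be smooth solutions on $\Pi$ that converge to $U$ locally uniformly, and in $C^2$ near each point $(0,\alpha)$, $\alpha\neq0$. Assume that $(W_n)$ is bounded on compact subsets of $\Pi$. Then $W_n$, $Y[U_n]$ and $Y_1[U_n]$ converge locally uniformly off the sonic curve to the corresponding quantities for $U$.
\end{lem}

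\begin{proof}
Let $p_n\to p$, where $p\in\Pi$ is not on the sonic curve. The characteristic of $U$ through $p$ joins $p$ to a point $(0,\alpha)$ within a compact subset of $\Pi$. As $U$ is locally Lipschitz, it is the limit of the characteristics of $U_n$ through $p_n$. Lemma \ref{l:jets} (i) shows that $Y_1[U_n](p_n)$ is bounded.

By \eqref{eq:Y}, the functions $Y[U_n]$ are thus locally uniformly Lipschitz off the sonic curve. They converge weakly, hence locally uniformly there. It follows that $W_n$, $Z_n$ and $q_n$ converge locally uniformly away from the sonic curve, its mirror image and the axis $r=0$.

Along the above characteristics, the coefficients ${\sf a}$ and ${\sf b}$ are therefore bounded, and converge at all times but at most two. By dominated convergence, $Y_1[U_n](p_n)$ has a limit that depends only on $p$. This means that $Y_1[U_n]$ converges locally uniformly, necessarily to its weak limit. Finally $2c\,\d_rY=rQ-Y_1$, so $\d_rY[U_n]$ converges uniformly near each point of the axis. By \eqref{eq:inv}, so does $W_n$.
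\end{proof}

\begin{proof}[Proof of Proposition \ref{p:core}]
Fix $\pi^\sharp\in\cO$. In the first four steps we construct a smooth solution that starts as $U_{\pi_*}$ and ends as $U_{\pi^\sharp}$.

\subsubsection*{Step 1: the data}
Choose a smooth path $\pi(\cdot)=(1+\delta(\cdot),M(\cdot))$ in $\cO$, equal to $\pi_*$ on $(-\infty,0]$ and to $\pi^\sharp$ on $[1,\infty)$. For $\eta\in(0,1]$ and $r>0$, set
$$
c_0(r):=\exp\Bigl(-\int_0^{\log r}\delta(\eta\zeta)\,d\zeta\Bigr),\qquad u_0(r):=M(\eta\log r)\,c_0(r).
$$
These data agree with those of $U_{\pi_*}$ for $r\leq1$. By Proposition \ref{p:local}, there is for small $t>0$ a smooth solution $U$ with these data which equals $U_{\pi_*}$ for $|r|\leq1/2$. We extend it to its maximal lifespan.

Let $\Lambda(t)$ be the solution of $\Lambda/c_0(\Lambda)=t$, and put
$$
U^t(t',r):=\frac t{\Lambda(t)}\,U\bigl(tt',\Lambda(t)r\bigr),\qquad \pi_t:=\pi(\eta\log\Lambda(t)).
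$$
The data of $U^t$ satisfy $|\d_r^jU^t(0,r)|\leq C_jr^{-j}$ for $r\geq1$, uniformly in $t$ and $\eta$. By Proposition \ref{p:local} (b) and a dilation, there is a fixed $r_0$ such that
\begin{equation}\label{eq:far}
|U^t|+|rW^t|\leq C\quad\hbox{for }\ 0\leq t'\leq1,\ \ |r|\geq r_0.
\end{equation}
We measure the distance to the family by the continuous function
$$
d(t):=\|W^t(1,\cdot)-W_{\pi_t}(1,\cdot)\|_{L^\infty(\R)}.
$$
Since $U=U_{\pi_*}$ near $(0,0)$, we have $d(t)=O(t)$ as $t\to0$. Fix $d_0>0$ smaller than the minimum of $G_1-G_2$ on the path. We shall prove the following.

\smallbreak\noindent{\bf Claim.} \emph{Consider pairs $(\eta_n,t_n)$ such that the solution exists and satisfies $d\leq d_0$ on $(0,t_n]$. Assume either that $\eta_n\to0$, or that $\eta_n$ is constant and $t_n\to\infty$. Then $d(t_n)\to0$.}
\smallbreak

It is enough to prove this along a subsequence of any given subsequence. Let $U_n:=U^{t_n}$, and assume that $\pi_{t_n}\to\pi=(\lambda,M)$. In both cases of the Claim, the data of $U_n$ converge to those of $U_\pi$ in $C^\infty_{loc}(\{r\neq0\})$. Moreover, for each fixed $t\in(0,1]$,
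\begin{equation}\label{eq:slow}
\pi_{tt_n}\to\pi,\qquad \Lambda(tt_n)/\Lambda(t_n)\to t^{1/\lambda}.
\end{equation}

\subsubsection*{Step 2: uniform convergence}
The bound $d\leq d_0$ gives $|W_n|\leq C/t$. Together with \eqref{eq:far}, it also shows that $U^{t}(1,\cdot)$ is uniformly bounded for $t\leq t_n$. Near $t=0$, $r\neq0$, and for $|r|\geq r_0$, Proposition \ref{p:local} gives smooth convergence of $U_n$ to $U_\pi$. By Ascoli's theorem, a subsequence of $(U_n)$ converges locally uniformly on $\Pi$ to a locally Lipschitz solution $U_\infty=(u,c)$. By \eqref{eq:slow},
\begin{equation}\label{eq:size}
|U_\infty(t,\cdot)|\leq Ct^{-\delta/\lambda}.
\end{equation}

In the variables $(u,\ell c)$, the difference $U_\infty-U_\pi$ solves a linear symmetric system. Its principal part is that of $U_\pi$, and its other coefficients are locally bounded. The energy estimate outside the characteristic cone of $U_\pi$ issued from $|x|=\alpha$ shows that the difference vanishes there, for every $\alpha>0$. Hence $U_\infty=U_\pi$ for $|r|\geq\xi_st^{1/\lambda}$.

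Inside the cone we use the relative energy of C. Dafermos \cite{Daf} and R. DiPerna \cite{DiP},
$$
E(t):=\int_{\R^3}\Bigl(\frac12\rho\,|u-u_\pi|^2+\frac{P(\rho|\rho_\pi)}{\gamma-1}\Bigr)dx,
$$
where $P(\rho|\rho_\pi):=P(\rho)-P(\rho_\pi)-P'(\rho_\pi)(\rho-\rho_\pi)\geq0$. The conservation laws for mass, momentum and energy pass to the uniform limit, and $U_\pi$ is $C^1$ with positive density. So the relative energy identity holds for $t>0$:
$$
E'(t)=-\int_{\R^3}\Bigl(\rho\,|u-u_\pi|^2\,\d_ru_\pi+P(\rho|\rho_\pi)\Bigl(\d_ru_\pi+\frac{2u_\pi}r\Bigr)\Bigr)dx.
$$
The integrand vanishes outside the cone. Inside, it is nonnegative by Proposition \ref{p:family} (ii). On the other hand, \eqref{eq:size} gives $E(t)\leq Ct^{(3-(\ell+2)\delta)/\lambda}$, which tends to $0$ with $t$. Therefore $E\equiv0$ and $U_\infty=U_\pi$.

\subsubsection*{Step 3: convergence of the gradient}
By Proposition \ref{p:family} (i), the Claim will follow if $W_n(1,r_n)-W_\pi(1,r_n)\to0$ for every sequence $(r_n)$. If $|r_n|\to\infty$, this follows from \eqref{eq:far}. If $r_n$ has a finite limit other than $\xi_s$, it follows from Lemma \ref{l:upgrade}.

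Suppose that $r_n\to\xi_s$. The characteristic $r_n(t)$ of $U_n$ through $(1,r_n)$ converges to the sonic curve, locally uniformly on $(0,1]$. Along it, $tZ_n$, $tq_n$ and $tc_n/r$ converge to their values for $U_\pi$. For $Z_n$, this is Lemma \ref{l:upgrade} at the mirror point. By \eqref{eq:W}, a subsequence of the bounded functions $tW_n(t,r_n(t))$ converges locally uniformly to a solution of
$$
t\,\frac{dG}{dt}=-a(G-G_1)(G-G_2),\qquad 0<t\leq1.
$$
The bound $d(tt_n)\leq d_0$ and \eqref{eq:slow} give $|G(t)-G_1|\leq d_0<G_1-G_2$ for all $t\in(0,1]$. But every solution other than $G_1$ leaves this interval as $t\to0$. So $G\equiv G_1=W_\pi(1,\xi_s)$, and the Claim is proved.

\subsubsection*{Step 4: global existence}
If $d$ reached the value $d_0$ for arbitrarily small $\eta$, the first times at which it did so would contradict the Claim. We may therefore fix $\eta$ so that $d<d_0$ on the whole lifespan. Then $U$ and $\nabla U$ stay bounded for $t$ in bounded intervals away from $0$, and $U$ is global by Proposition \ref{p:local} (a). The second case of the Claim gives $d(t)\to0$ as $t\to\infty$.

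\subsubsection*{Step 5: approaching the state of rest}
We apply this with $\pi^\sharp=\pi_n=(1+\delta_n,M_n)$, the sequence of Proposition \ref{p:family} (vi). We now let $U_n:=U^{t_n}$, where $t_n$ is so large that
\begin{itemize}
\item $\pi_t=\pi_n$ and $d(t)\leq1/n$ for $t\geq t_n/n$,
\item $U_n(0,r)=(M_n,1)\,r^{-\delta_n}$ for $r\geq1/n$.
\end{itemize}
Then $\sup_{1/n\leq t\leq1}t\|W_n(t)\|_{L^\infty}\to0$. By Proposition \ref{p:local} (c), $U_n\to\bar U$ smoothly on compact subsets of $\Pi\cap\{|r|>2t\}$. Hence $U_n\to\bar U$ in $C^1_{loc}(\Pi)$. Lemma \ref{l:upgrade} and the relation $2c\,\d_rY=rQ-Y_1$ give the last assertion.
\end{proof}

\section{The small amplitude stage: spreading of the outgoing wave}\label{s:small}

Fix $\beta\in(1/2,1)$. We consider smooth data at time $t=1$, equal to $\bar U$ for $|r|\geq2R$, and such that
\begin{align}
|Y|&\leq C_0\sigma\langle r\rangle^{-\beta}\ \hbox{ on }\R,&
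Y&\geq C_0^{-1}\sigma\langle r\rangle^{-\beta}\ \hbox{ for }|r|\leq R,\label{eq:H1}\\
|\d_rY|&\leq C_0\sigma\langle r\rangle^{-\beta-1}\ \hbox{ for }r\leq\tfrac12,&
|\d_r^jY|&\leq K_j\langle r\rangle^{-\beta-j}\ \hbox{ on }\R,\ j\geq1.\label{eq:H2}
\end{align}
The constants $K_j$ may be arbitrarily large. The lower bound in \eqref{eq:H1} is a rarefaction condition. Conditions of this type are used to obtain global solutions in \cite{Wang,ASY}. Here we use it to gain regularity.

\begin{prop}\label{p:small}
There is $\sigma_0=\sigma_0(\gamma,\beta,C_0)>0$ with the following property. Let $0<\sigma\leq\sigma_0$, let $R$ be large, and put $L:=R^\beta$ and $T:=e^L$. Then the solution is smooth on $[1,T]$, it satisfies $|U-\bar U|\leq C\sigma$, and
$$
\|U(T)-\bar U\|_{L^2(\R^3)}\leq CR^{3/2-\beta},\qquad \|\nabla^kU(T)\|_{L^2(\R^3)}\leq C_kL^{2-k}\quad(k\geq2).
$$
The constants $C_k$ depend on $\sigma$ and on the $K_j$, but not on $R$.
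\end{prop}

\begin{proof}
Write $\tau:=t+|r|$. We label a characteristic by its position $\alpha$ at time $1$, and put $A:=1+|\alpha|$.

\subsubsection*{Step 1: Lipschitz bounds}
In this step, constants depend only on $\gamma$, $\beta$ and $C_0$. Assume that on some interval $[1,T']\subset[1,T]$,
\begin{equation}\label{eq:boot}
|u|+|c-1|\leq\sigma^{3/4}\tau^{-\beta},\qquad
|W|\leq\left\{\begin{array}{ll}\sigma^{3/4}\tau^{-\beta-1}&\hbox{if }r\leq t/2,\\[0.5ex] \sigma^{3/4}\tau^{-1}&\hbox{if }r\geq t/2.\end{array}\right.
\end{equation}
We shall recover these bounds with $C\sigma$ in place of $\sigma^{3/4}$. At $t=1$, the improved bounds follow from \eqref{eq:inv}, \eqref{eq:H1} and \eqref{eq:H2}.

From \eqref{eq:boot} we get $|q|\lesssim\sigma^{3/4}\tau^{-\beta-1}$ and $|Y|\lesssim\sigma^{3/4}$. Characteristics have speed in $[0.9,1.1]$, so $\tau\approx t+A$ along them. Let $t_\alpha\geq1$ be the first time at which $r\geq t/2$, or $T'$ if there is none. Then $t_\alpha\lesssim A$, and the characteristic stays in $r\geq t/2$ afterwards. In particular $\tau\approx A$ in the region $r\leq t/2$.

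Since $Q$ has no term in $Z^2$, and $rW=Y+O(\sigma^{3/4}\tau^{-\beta})$, Equation \eqref{eq:Y} gives
$$
\d_+Y=-\frac{aY^2}r\,{\bf 1}_{t>t_\alpha}+O(\sigma^{3/2}\tau^{-\beta-1}).
$$
Along the characteristic, define $J:=1$ for $t\leq t_\alpha$, and $J:=\exp\int_{t_\alpha}^taY r^{-1}dt'$ for $t\geq t_\alpha$. We have $J\leq(1+t/A)^{C\sigma^{3/4}}$. Integrating $\d_+(JY)$ therefore yields
$$
JY=Y(1,\alpha)+O(\sigma^{3/2}A^{-\beta}).
$$
For $t\geq t_\alpha$, we have $\d_+J=aJY/r$ and $r\approx t+A$. Hence, by \eqref{eq:H1},
\begin{equation}\label{eq:J}
\begin{aligned}
&J\approx1+\sigma A^{-\beta}\log\frac{t+A}{t_\alpha+A}&&\hbox{if }|\alpha|\leq R,\\
&|J-1|\lesssim\sigma R^{-\beta}\log T=\sigma&&\hbox{if }|\alpha|\geq R.
\end{aligned}
\end{equation}
Thus $J\gtrsim1$, and
\begin{equation}\label{eq:Ybound}
|Y|\lesssim\sigma A^{-\beta}.
\end{equation}

Next, in the region $r\leq t/2$,
$$
|\d_+Y_1|\lesssim\tau^{-1}|Y_1|+\sigma^{3/2}\tau^{-\beta-2}.
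$$
This follows from Lemma \ref{l:jets} (i) if $|r|\leq t/2$, and from Lemma \ref{l:jets} (ii) if $r\leq-t/2$. A characteristic spends a time $O(A)$ in this region. Using $Y_1=rQ-2c\,\d_rY$ and \eqref{eq:H2}, we obtain
\begin{equation}\label{eq:Y1bound}
|Y_1|+|\d_rY|\lesssim\sigma\tau^{-\beta-1}\quad\hbox{for }\ r\leq t/2.
\end{equation}

For $|r|\leq t/2$, the improved bounds follow from \eqref{eq:inv}, \eqref{eq:Ybound} and \eqref{eq:Y1bound}. For $|r|\geq t/2$, note that \eqref{eq:boot} gives $|r'-t+1-\alpha|\leq t^{1-\beta}$, where $\alpha$ is the label of the point $(t,r')$. Hence \eqref{eq:Ybound} implies that
$$
\int_{-|r|}^{|r|}|Y(t,r')|\,dr'\lesssim\sigma\bigl(t^{1-\beta}+|r|^{1-\beta}\bigr).
$$
By \eqref{eq:inv}, $|u|+|c-1|\lesssim\sigma\tau^{-\beta}$. The bounds on $W=(Y-2u-\ell(c-1))/r$ follow as well. For small $\sigma$ this closes the bootstrap. The solution thus exists on $[1,T]$, and all the above estimates hold there.

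The energy relative to $\bar U$ is conserved, and is equivalent to $\|U-\bar U\|_{L^2}^2$. At $t=1$ it is $O(R^{3-2\beta})$, which gives the $L^2$ bound. From now on, constants may also depend on $k$, $\sigma$ and the $K_j$.

\subsubsection*{Step 2: higher derivatives in the region $r\leq t/2$}
Let $m_k(t):=\sup_{|r|\leq t/2}|\d_r^kY|$. We prove by induction that
\begin{equation}\label{eq:inner}
m_k(t)\lesssim t^{-\beta-k},\qquad |Y_k|\lesssim\tau^{-\beta-k}\quad\hbox{if }\ r\leq-t/2\ \hbox{ or }\ r=t/2.
\end{equation}
The cases $k=0,1$ are known. At $t=1$, \eqref{eq:H2} and Lemma \ref{l:jets} (iii) give $|Y_k|\lesssim\langle r\rangle^{-\beta-k}$ for all $k$ and all $|r|\geq1/2$.

Let $k\geq2$. For $r\leq-t/2$, Lemma \ref{l:jets} (ii) gives $|\d_+Y_k|\lesssim\tau^{-1}|Y_k|+\tau^{-\beta-k-1}$. This proves the bound on $Y_k$ there. By Lemma \ref{l:jets} (iii), the same bound holds for $\d_r^kY$ on $r=-t/2$.

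A characteristic that lies in $|r|\leq t/2$ at time $t$ has been in this region for times in $[\max(1,t/4),t]$ only. It either started there or entered through the left side. So Lemma \ref{l:jets} (iv) gives
$$
m_k(t)\lesssim t^{-\beta-k}+\int_{\max(1,t/4)}^t(t')^{-\beta-1}m_k(t')\,dt'.
$$
Gronwall's lemma bounds $t^{\beta+k}m_k$. Applying Lemma \ref{l:jets} (iii) on $r=t/2$ completes the induction.

\subsubsection*{Step 3: higher derivatives in the region $r\geq t/2$}
Put $y_k:=J^{k+2}Y_k$. We prove by induction that
\begin{equation}\label{eq:outer}
|y_k|\lesssim A^{-\beta-k}\quad\hbox{for }\ k\geq1,\ \ t\geq t_\alpha.
\end{equation}
By Step 2, this holds at $t=t_\alpha$. In the present region, $u$, $c-1$ and $\wt Y$ are $O(\tau^{-\beta})$, and $r\approx\tau\gtrsim A$. A monomial of $\cP_k$ of degree at least two in $r^{-1}$ only involves fields of weight less than $k$. By \eqref{eq:Ybound} and the induction hypothesis, it is $O(A^{1-\beta-k}\tau^{-2})$. The factor $J^{k+2}$ cancels the term $-(k+2)aYY_k/r$. Hence
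$$
|\d_+y_k|\lesssim\frac{|y_k|}{\tau^{\beta+1}}+\frac{A^{-2\beta-k}}{\tau J^2}+\frac{J^{k+2}A^{1-\beta-k}}{\tau^2}\cdotp
$$
From \eqref{eq:J} we get
$$
\int_{t_\alpha}^T\frac{dt}{\tau J^2}\lesssim A^\beta,\qquad \int_{t_\alpha}^T\frac{J^{k+2}}{\tau^2}\,dt\lesssim\frac1A\cdotp
$$
When $|\alpha|\geq R$, the first inequality uses $\log T=R^\beta\leq A^\beta$. Gronwall's lemma gives \eqref{eq:outer}.

\subsubsection*{Step 4: Sobolev norms at time $T$}
Let $t=T$ and $r\geq T/2$. We have $AJ\gtrsim L+A$. If $|\alpha|\geq R$, this is because $R\geq L$. If $|\alpha|\leq R$, it is because the logarithm in \eqref{eq:J} is at least $L-\log(CR)\geq L/2$. We also have $r\gtrsim L+A$.

By \eqref{eq:inner} and \eqref{eq:outer}, every field of weight $i$ is thus $O((L+A)^{-i})$. Lemma \ref{l:jets} (iii) gives
$$
|\nabla^kU|\lesssim r^{-1}(L+A)^{1-k}.
$$
The Jacobian of the characteristic flow is $\d r/\d\alpha=\exp\int_1^T(aW+bZ)\,dt$. By Step 1, it is at most $CJ\lesssim L$. So for $k\geq2$,
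$$
\int_{|x|\geq T/2}|\nabla^kU|^2\,dx\lesssim L\int_\R(L+A)^{2-2k}\,d\alpha\lesssim L^{4-2k}.
$$

For $|r|\leq T/2$, \eqref{eq:inv} gives $|\d_r^k(u,c)|\lesssim m_k(T)$. The same bound holds for $\nabla^kU$. To see this, subtract from $u$ and $c$ their Taylor polynomials of degree $k-1$ at $r=0$, which by parity define polynomials in $x$ of degree less than $k$. This region contributes $O(T^{3/2-\beta-k})$ to the $L^2$ norm, which is smaller than $L^{2-k}$.
\end{proof}

\section{The proof of Theorem \ref{th:main}}\label{s:end}

\subsubsection*{Step 1: joining the two stages}
Let $\beta\in(1/2,1)$. Take a smooth even function $\varphi>0$, equal to $1$ for $|r|\leq10$ and to $|r|^{-\beta}$ for $|r|\geq20$. Take also an even cut-off function $\chi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $R\geq20$, set
$$
U^\flat:=(0,c^\flat),\qquad c^\flat(r):=1+\sigma\,\chi\Bigl(\frac rR\Bigr)\,\frac1r\int_0^r\varphi.
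$$
Then $Y[U^\flat]=\ell\sigma\varphi$ for $|r|\leq R$, and $|\d_r^jY[U^\flat]|\leq C_j\sigma\langle r\rangle^{-\beta-j}$ on $\R$, uniformly in $R$.

Let $U_n$ be given by Proposition \ref{p:core}, and let $U_n^\sigma(t,r):=(1+\sigma)U_n(t,r/(1+\sigma))$. At $t=1$ and for $|r|\leq10$, it converges to $(0,1+\sigma)$, which is the value of $U^\flat$ there. Take an even cut-off function $\psi$, equal to $1$ for $|r|\leq8$ and to $0$ for $|r|\geq9$, and define
$$
U(1,\cdot):=\psi\,U_n^\sigma(1,\cdot)+(1-\psi)\,U^\flat.
$$
The difference $Y[U]-Y[U^\flat]$ is supported in $|r|\leq9$ and does not depend on $R$. As $n\to\infty$ it tends to $0$ uniformly, and its derivative tends to $0$ uniformly on $r\leq1/2$.

Consequently there is $C_0=C_0(\gamma,\beta)$ such that, for every small $\sigma$ and for $n\geq n(\sigma)$, Conditions \eqref{eq:H1} and \eqref{eq:H2} hold with constants $K_j$ independent of $R$. We may also assume that $U(1,\cdot)-\bar U$ is $O(\sigma)$ in $C^3(\{|x|\geq3\})$. We fix $\sigma$ small, and then $n$.

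For $1\leq t\leq T$, the solution is given by Proposition \ref{p:small}. For $0\leq t\leq1$, Proposition \ref{p:local} (c) gives a smooth solution in $\{|x|\geq3+2(1-t)\}$. It coincides with $U_n^\sigma$ where, in addition, $|x|\leq8-2(1-t)$. We extend it by $U_n^\sigma$ inside. This produces a smooth solution $U$ on $([0,T]\times\R^3)\setminus\{(0,0)\}$. It is equal to $\bar U$ outside a bounded set, and to an image of $U_{\pi_*}$ under \eqref{eq:scaling} near $(0,0)$.

\subsubsection*{Step 2: reversing time and rescaling}
Let $T_\eps:=T/R$, and consider the solution
$$
(t,x)\longmapsto(-u,c)(T-Rt,Rx),\qquad 0\leq t\leq T_\eps.
$$
It has the two properties listed in the theorem. Indeed, by self-similarity, every image of $U^{\rm imp}$ under \eqref{eq:scaling} is of the form $\theta U^{\rm imp}(t,x/\theta)$. By Proposition \ref{p:small}, its data $U_0$ satisfy
$$
\|U_0-\bar U\|_{L^2}\lesssim R^{-\beta},\qquad
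\|\nabla^kU_0\|_{L^2}\lesssim R^{k-3/2}L^{2-k}\leq R^{(1-\beta)k+1/2}.
$$
For $k\geq s$, interpolation gives
$$
\|U_0-\bar U\|_{H^s}\lesssim R^{-\beta+(1-\beta)s+2s/k}.
$$
Since $c_0$ is uniformly close to $1$, the same bound holds for $\rho_0-1=c_0^\ell-1$.

We choose $\beta$ so close to $1$, and $k$ so large, that the right-hand side is at most $L^{-1/(1+\kappa/2)}$. Finally we choose $R$ such that $L=\eps^{-1-\kappa}$. For small $\eps$, we get $\|(\rho_0-1,u_0)\|_{H^s}\leq\eps$ and $T_\eps\leq e^L=\exp(\eps^{-1-\kappa})$. The theorem is proved. \qed

\section{Appendix}

We first record the classical facts on symmetric hyperbolic systems that were used above \cite{Kato,Majda}. They apply to \eqref{eq:uc} in the unknown $(u,\ell c)$, with no lower bound on $c$, and the positivity of $c$ is preserved. Items (b) and (c) follow from the theory in the whole space, by extending the data and using the finite speed of propagation.

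\begin{prop}\label{p:local}
\begin{enumerate}
\item[(a)] Data that are bounded together with all their derivatives give a unique local solution in the same class. It can be continued as long as $U$ and $\nabla U$ remain bounded.
\item[(b)] For every $K$ there is $t_K>0$ such that smooth data with norm at most $K$ in $C^3(\bar B(x_0,1))$ determine a unique smooth solution on $[-t_K,t_K]\times B(x_0,1/2)$. Its $C^1$ norm is bounded in terms of $K$.
\item[(c)] Smooth data that are close enough to $\bar U$ in $C^3(\bar B(x_0,2))$ determine a unique smooth solution on $\{|x-x_0|\leq2-2|t|\}$.
\end{enumerate}
In {\rm(b)} and {\rm(c)}, the solution depends continuously on the data in the $C^\infty$ topology.
\end{prop}

\begin{proof}[Proof of Lemma \ref{l:jets}]
From \eqref{eq:first} we get
$$
[\d_+,\d_-]=\Gamma\,(\d_+-\d_-),\qquad \Gamma:=a(W+Z)+2q/\ell.
$$
So the functions $\cP_k:=\d_+Y_k$ satisfy
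\begin{equation}\label{eq:rec}
\cP_0=rQ,\qquad \cP_{k+1}=\d_-\cP_k+\Gamma\,(\cP_k-Y_{k+1}).
\end{equation}

To get (i), we take $k=0$ and use $u=rq$, together with
$$\displaylines{
r\d_-W=Y_1+(4c-u)W+2cq,\qquad r\d_-q=-cW+(c-u)q,\cr
r\d_-Z=c(W+Z-2q)-r(aZ+bW)Z-rq(Z-W)/\ell.}
$$

For (ii), observe that
\begin{equation}\label{eq:lin}
rW=Y-2u-\ell(c-1),\qquad rZ=-\wt Y-2u+\ell(c-1),\qquad rq=u.
\end{equation}
Hence $r\Gamma$ is a linear form in $(u,c-1,Y,\wt Y)$, in which $Y$ has coefficient $a$. Likewise, $r\cP_0$ is a quadratic form in these fields. The coefficient of $Y^2$ is $-a$, and that of $\wt Y^2$ is $0$. The operator $\d_-$ acts as follows:
\begin{itemize}
\item $\d_-Y_i=Y_{i+1}$ and $\d_-r^{-1}=(c-u)r^{-2}$;
\item $\d_-u$ and $\d_-c$ are $c/r$ times linear forms in $(u,c-1,Y)$;
\item $\d_-\wt Y=\wt\cP_0$ is $r^{-1}$ times a quadratic form in $(u,c-1,Y,\wt Y)$.
\end{itemize}
Thus $\d_-$ raises the weight by one and does not lower the number of fields. It also preserves the presence of a field other than $\wt Y$. Only the rule $\d_-Y_i=Y_{i+1}$ leaves the degree in $r^{-1}$ unchanged. Assertion (ii) now follows from \eqref{eq:rec} by induction. The coefficient of $YY_1/r$ in $\cP_1$ is $-3a$, and each further step adds $-a$.

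For (iii), we add the rules $\d_+Y_i=\cP_i$, $\d_-\wt Y_i=\wt\cP_i$ and $\d_+\wt Y_i=\wt Y_{i+1}$, and those for $\d_+u$, $\d_+c$ and $\d_+r^{-1}$. We then argue by induction, using $\d_r=(\d_+-\d_-)/(2c)$.

For (iv), let $F$ be one of $W$, $Z$ and $q$. For $|r|\leq r_0$, \eqref{eq:inv} gives $|\d_r^i(u,c-1)|\lesssim m_i$ and $|\d_r^iF|\lesssim m_{i+1}$. With \eqref{eq:lin}, we also get $|r\d_r^iF|\lesssim m_i$ for $i\geq1$. Now
$$
\d_+\d_r^kY=r\,\d_r^kQ+k\,\d_r^{k-1}Q-\sum_{i=1}^k\binom ki\d_r^i(u+c)\,\d_r^{k+1-i}Y.
$$
In each term of $r\d_r^kQ$, we attach $r$ to the factor that carries more derivatives. Every term is then bounded by $Cm_im_{k+1-i}$ for some $1\leq i\leq k$.
\end{proof}

\end{document}
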